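\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\makeatletter
\renewcommand\paragraph{\@startsection{paragraph}{4}{\z@}%
  {1.25ex \@plus1ex \@minus.2ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother

\newcommand*\Z{\mathbf Z}
\newcommand*\Q{\mathbf Q}
\newcommand*\R{\mathbf R}
\newcommand*\C{\mathbf C}
\newcommand*\PP{\mathbf P}
\newcommand*\HH{\mathbf H}
\newcommand*\cO{\mathcal O}
\newcommand*\cL{\mathcal L}
\newcommand*\cA{\mathcal A}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\End{End}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\len{len}
\DeclareMathOperator\dist{dist}
\newcommand\mat[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\newtheorem{Theorem}{Theorem}
\newtheorem{ExternalTheorem}{Theorem}
\renewcommand\theExternalTheorem{\Alph{ExternalTheorem}}
\newtheorem{Conjecture}{Conjecture}
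\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Curves of small gonality on Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In each dimension, only finitely many Hilbert modular varieties, of any
field and any congruence level, contain a curve of given gonality outside
their special subvarieties. We deduce uniform bounds for abelian varieties
with real multiplication over function fields, and the minimal model of all
but finitely many Hilbert modular surfaces.
\end{abstract}

\maketitle

{\small Keywords: congruence subgroup, Hilbert modular variety, gonality,
minimal model}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a totally real number field of degree $d\geqslant2$, with ring of
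integers $\cO$. Through the real embeddings of $F$, the group $\SL(2,F)$ acts
on $X=\HH^d$. A subgroup $\Gamma$ that is commensurable with $\SL(2,\cO)$ and
contains a principal congruence subgroup is a \textbf{congruence lattice}.
The quotient $M=\Gamma\backslash X$ is a \textbf{Hilbert modular variety}.

Quaternion algebras over the proper subfields of $F$ give rise to the
\textbf{special subvarieties} of $M$ (see \S\,\ref{sec:planes}). For $d=2$
these are the modular curves of Hirzebruch and Zagier. We call an irreducible
algebraic curve in $M$ \textbf{generic} if it lies in no special subvariety.
Its \textbf{gonality} is the least degree of a map from its smooth projective
model onto $\PP^1$.

Rational curves exist for every $F$: the diagonal maps
$\SL(2,\Z)\backslash\HH$ to $\SL(2,\cO)\backslash X$. The problem we consider
is whether \emph{generic} curves of bounded gonality exist on infinitely many
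Hilbert modular varieties of a given dimension. In terms of abelian varieties
with real multiplication, it combines the function field forms of two
problems: Coleman's finiteness conjecture for endomorphism rings (see
\cite{BFGR}), and Serre's uniformity question for Galois images. We show that
the answer is no.

\paragraph{Earlier results about curves of small gonality.}
In dimension one, only finitely many congruence modular curves have a given
genus \cite{Den} or a given gonality \cite{Zo,Ab}. In higher dimension, the
covers of high \emph{principal} level contain no curve of small genus or
gonality \cite{Na,HT2,Br}. Bakker and Tsimerman \cite{BT2} treated the groups
$\Gamma_1(\mathfrak n)$, uniformly in $F$:

\begin{ExternalTheorem}
\label{thm:BT}
Let $A$ be an abelian variety with real multiplication and without isotrivial
part, over the function field of a complex curve. Its torsion is bounded in
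terms of $\dim A$ and the gonality of the curve.
\end{ExternalTheorem}

They also proved the geometric Frey--Mazur conjecture \cite{BT1}. A torsion
bound for general abelian varieties appears in a recent preprint of Looper and
Yap \cite{LY}. At level one, Rousseau and Touzet \cite{RT} proved that entire
curves are algebraically degenerate for all but finitely many $F$ of given
degree. As far as we know, no earlier result bounds the field $F$ in terms of
the gonality of a generic curve, even for rational curves on surfaces.

The rational curves on surfaces are the subject of a classical conjecture. Let
$F$ be quadratic of discriminant $D$, let $\mathfrak a$ be an ideal, and let
$Y$ be the minimal resolution of the compactification of
$\SL(\cO\oplus\mathfrak a)\backslash\HH^2$ by its cusps. Blow down the modular
curves that are exceptional. Then blow down the curves resolving quotient
singularities as they become exceptional. Call the result $Y^0$.

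\begin{Conjecture}[Hirzebruch, Van de Ven, Zagier]
\label{conj:min}
If $Y^0$ is not rational, it is minimal.
\end{Conjecture}

See \cite{HV}, \cite{HZ} and \cite[Ch.~VII]{vdG}, where the modular curves to
be blown down are listed explicitly; we work with the intrinsic description
above. The conjecture has been checked for special families of discriminants,
notably by Hermann \cite{He}.

\paragraph{Statement of results.}

\begin{Theorem}
\label{thm:main}
Fix $d\geqslant2$ and $k\geqslant1$. Up to conjugation by $\GL(2,F)$, there
are only finitely many pairs $(F,\Gamma)$, with $F$ totally real of degree $d$
and $\Gamma$ a congruence lattice, such that $\Gamma\backslash X$ contains a
generic curve of gonality at most $k$.
\end{Theorem}

\begin{Corollary}
\label{cor:surfaces}
Given $k$, if $D$ is large enough, then every curve of gonality at most $k$ on
a Hilbert modular surface of $\Q(\sqrt D)$ is modular. In particular this
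holds for rational and elliptic curves.
\end{Corollary}

\begin{Corollary}
\label{cor:av}
Let $K$ be the function field of a complex curve of gonality at most $k$. Let
$A/K$ be a non-isotrivial abelian variety of dimension $d\geqslant2$ such that
$F=\End(A_{\overline K})\otimes\Q$ is a totally real field of degree $d$. Then
$\End(A_{\overline K})$ belongs to a finite set of rings depending only on $d$
and $k$. Moreover the Galois image contains a subgroup, of index bounded in
terms of $d$ and $k$, of the group of $F$-linear automorphisms of determinant
one of the adelic Tate module.
\end{Corollary}

\begin{Theorem}
\label{thm:minimal}
Conjecture \ref{conj:min} holds for all but finitely many $D$, and for every
$\mathfrak a$.
\end{Theorem}

\begin{Remark}
We do not make the finite exceptional sets explicit. In particular,
Conjecture \ref{conj:min} is not settled here for the remaining
discriminants.
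\end{Remark}

\paragraph{Link with the congruence problem.}
Our starting point is the argument by which Hubert and Leli\`evre \cite{HL},
following K\"uhnlein and Schmith\"usen, show that Veech groups in genus two
are noncongruence. A subgroup of $\SL(2,\Z)$ containing $\mat1k01$ and
$\mat10{k'}1$ surjects modulo every integer prime to $kk'$. So if it is a
congruence subgroup, two narrow cusps severely restrict its index.

We use the same principle with any group generated by short elements in place
of the two parabolics (Proposition \ref{prn:short}). A curve of small gonality
produces many short elements. In a congruence lattice of large covolume, they
must be defined over a proper subfield, so the curve spends a definite part of
its area near certain totally geodesic subspaces. We then show that a generic
curve cannot do this.

Three other ideas are borrowed. Finiteness from bounded traces goes back to
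Deligne \cite{De}. The use of annuli to exploit gonality comes from Korevaar
\cite{Ko}. Volume estimates near diagonals and conjugate diagonals are due to
Hwang and To \cite{HT1} and to Bakker and Tsimerman \cite{BT1}.

\section{Background}

\subsection{Lattices and cusps}

We write $z=(z_\sigma)$ and $z_\sigma=x_\sigma+iy_\sigma$, where $\sigma$ runs
over the real embeddings of $F$. We give $X$ the product of the hyperbolic
metrics, and set $\omega_\sigma=dx_\sigma\wedge dy_\sigma/y_\sigma^2$ and
$\omega=\sum\omega_\sigma$.

Traces in $\Gamma$ are algebraic integers. If $\gamma$ moves some point at
most $R$, all conjugates of $\tr\gamma$ have absolute value at most
$2\cosh(R/2)$. So $\tr\gamma$ lies in a finite set depending only on $d$ and
$R$.

A subgroup is \textbf{reducible} if it fixes a point of $\PP^1(\C)$. This
means that all its commutators have trace $2$, so it does not depend on
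$\sigma$. An irreducible virtually solvable subgroup of $\SL(2,\C)$ is finite
or dihedral, and therefore has torsion.

\begin{Lemma}
\label{lem:pair}
If a set $S$ generates an irreducible group, then $S\cup S^2$ contains
$\alpha,\beta$ with $\tr[\alpha,\beta]\ne2$.
\end{Lemma}

\begin{proof}
Suppose any two elements of $S\cup S^2$ share a fixed point. Let $p,q$ be the
fixed points of a noncentral $\alpha\in S$. If $\beta\in S$ moves $q$ and
$\gamma\in S$ moves $p$, then $\beta$ fixes $p$ and $\gamma$ fixes $q$. Hence
$\beta\gamma$ fixes neither, which is excluded. So $S$ fixes $p$ or $q$.
\end{proof}

Every $\Gamma$ preserves an $\cO$-lattice $\cL\subset F^2$. We call $\Gamma$
\textbf{fine} if it acts trivially on $\cL/3\cL$ for some such $\cL$. Fine
lattices are torsion-free. Every congruence lattice contains a fine one of
index at most $3^{4d^2}$. We also use the fact that a lattice in
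$\PSL(2,\R)^m$ lies in only finitely many discrete subgroups \cite{Wa}.

\paragraph{Cusps.}
Move a cusp $\xi\in\PP^1(F)$ to $\infty$. Let $m_\xi$ be the least value of
$\prod|b_\sigma|$ over the nonzero translations $z\mapsto z+b$ in $\Gamma$.
The \textbf{height} at $\xi$ is
\[
H_\xi(z)=\Bigl(\prod y_\sigma\big/m_\xi\Bigr)^{1/d}.
\]
It is invariant under the stabiliser of $\xi$, and $\log H_\xi$ is
$1$-Lipschitz.

\begin{Lemma}
\label{lem:heights}
If $\xi\ne\eta$, then $H_\xi H_\eta\leqslant1$.
\end{Lemma}

\begin{proof}
Take $\xi=\infty$ and $\eta=0$, and let $\mat1b01$ and $\mat10c1$ realise
$m_\xi$ and $m_\eta$. Their product has trace $2+bc$, so $bc$ is a nonzero
algebraic integer. Hence
$(H_\xi H_\eta)^d=\prod(y_\sigma/|z_\sigma|)^2/|N(bc)|\leqslant1$.
\end{proof}

We set $H=\max(1,\sup_\xi H_\xi)$. By reduction theory, $H$ is a proper
function on $M$.

\subsection{Planes and special subvarieties}
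\label{sec:planes}

Let $B\subset\mathrm M_2(F)$ be a quaternion algebra whose centre is a
subfield $F'\subset F$ of degree $m$. Restriction to $F'$ divides the
embeddings $\sigma$ into $m$ blocks. Order the embeddings once and for all,
and let $\sigma^*$ be the first element of the block of $\sigma$. There is
$g_\sigma\in\GL(2,\R)$, unique up to scalars, with
$\sigma(\beta)=g_\sigma\,\sigma^*(\beta)\,g_\sigma^{-1}$ for all $\beta\in B$.
It acts on $\HH$ by an isometry, which is antiholomorphic if
$\det g_\sigma<0$.

The \textbf{plane} of $B$ is
\[
Z=\{z\in X: z_\sigma=g_\sigma z_{\sigma^*}\text{ for all }\sigma\}\cong\HH^m,
\]
and $m$ is its \textbf{degree}. The plane determines the blocks and the
$g_\sigma$, hence $B$. So its stabiliser $\Gamma_Z$ is the normaliser of $B$
in $\Gamma$. We say that $Z$ is \textbf{complex} if all $\det g_\sigma$ are
positive. The special subvarieties of $M$ are the images of the complex planes
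of degree $m<d$.

Let $\Lambda\subset\Gamma$ be finitely generated and not virtually solvable.
The squares of its elements generate a finite-index subgroup $\Lambda^{(2)}$.
The $\Q$-span $B(\Lambda)$ of $\Lambda^{(2)}$ is a quaternion algebra, whose
centre $F'$ is the invariant trace field \cite[Ch.~3]{MR}. It is normalised by
$\Lambda$. We need strong approximation in the following form \cite{We,Pi}.

\begin{ExternalTheorem}
\label{thm:SA}
The closure of $\Lambda^{(2)}$ in the group of finite adelic points of the
norm one group $B(\Lambda)^1$ over $F'$ is open.
\end{ExternalTheorem}

\subsection{Curves}

In this subsection $\Gamma$ is fine. Let $U\to M$ be the normalisation of a
closed irreducible algebraic curve, and $\overline U$ its smooth completion.
Forms on $M$ are pulled back to $U$, and a $\Gamma$-invariant subset of $X$
also denotes its preimage in $U$.

\paragraph{Notation.}
Let $a=\int_U\omega$ be the \textbf{area} of the curve, and let
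$\omega_{\min}=\min_\sigma\omega_\sigma$, the minimum being taken pointwise on
$U$. Let $\lambda$ be the area form of the Poincar\'e metric of $U$. By the
Schwarz lemma, $\omega_\sigma\leqslant\lambda$.

\begin{Lemma}
\label{lem:euler}
If the curve has gonality at most $k$, then $\lambda(U)\leqslant C_1a$, where
$C_1$ depends only on $d$ and $k$.
\end{Lemma}

\begin{proof}
Apply Zarhin's trick \cite{Za}, which gives a principal polarisation on
$(A\times A^\vee)^4$, to the family of abelian varieties defined by $\cL$. We
obtain an algebraic immersion of $M$ in the moduli space $\cA$ of principally
polarised abelian varieties of dimension $8d$ with full level $3$ structure.
Fix a Baily--Borel embedding of $\cA$ in a projective space. The degree of the
map from $\overline U$ to this space is a fixed multiple of $a$ \cite{Mu}.

Let $U_0$ be the normalisation of the image of $U$ in $\cA$, and $e_0$ the
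degree of this image. The map $U\to U_0$ is locally injective. It sends
punctures to punctures, because these have nontrivial monodromy. So it is a
finite unramified cover.

The curve $U_0$ has gonality at most $k$. A function of degree at most $k$ and
a general linear projection generate its function field, so its genus is at
most $ke_0$ by Castelnuovo's inequality. Its punctures lie on a hypersurface
of bounded degree that contains the boundary of $\cA$ but not the curve. So
there are $O(e_0)$ of them, and $-\chi(U_0)=O(ke_0)$. Multiply by the degree
of $U\to U_0$ and apply Gauss--Bonnet.
\end{proof}

Except in \S\,\ref{sec:low}, gradients and Laplacians on $U$ refer to the
metric induced by $X$. We write $dd^cu=(\Delta u)\,\omega$, so that
$dd^c(-\log y_\sigma)=\omega_\sigma$.

\begin{Lemma}
\label{lem:stokes}
Let $\theta$ be a bounded, locally Lipschitz $1$-form on $U$. If
$d\theta\geqslant\mu_1-\mu_2$ with $\mu_1,\mu_2\geqslant0$, then
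$\int\mu_1\leqslant\int\mu_2$.
\end{Lemma}

\begin{proof}
The function $\eta_s=\max(0,\min(1,2-s^{-1}\log H))$ has compact support and
gradient at most $1/s$. So $\int\eta_s\,d\theta=O(a/s)$. Let $s\to\infty$.
\end{proof}

On $\{H_\xi>1\}$, the form $\sum dx_\sigma/y_\sigma$ is a bounded invariant
primitive of $\omega$. Multiplying it by $\min(1,s^{-1}\log H)$ and applying
the lemma gives
\begin{equation}
\label{eq:deep}
\omega\{H\geqslant e^s\}\leqslant C(d)\,a/s .
\end{equation}

\section{Strategy for the proof of Theorem \ref{thm:main}}

\subsection{A sufficient condition for finiteness}

\begin{Proposition}
\label{prn:short}
Fix $d$ and $R$. Let $\Gamma$ be a congruence lattice. Let
$\Lambda\subset\Gamma$ be a subgroup that is not virtually solvable and is
generated by elements moving a point $z$ at most $R$. Let $Z$ be the plane of
$B(\Lambda)$.

\textup{(i)} Up to isometry, the action of $\Gamma_Z$ on $Z$ is one of
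finitely many lattices, and $z$ is at bounded distance from one of finitely
many $\Gamma_Z$-orbits in these models.

\textup{(ii)} If $Z$ has degree $d$, then up to conjugation $(F,\Gamma)$
belongs to a finite set.

The finite sets and the bound depend only on $d$ and $R$.
\end{Proposition}

\begin{proof}
Take $\alpha,\beta$ from Lemma \ref{lem:pair}. Then
$1,\alpha,\beta,\alpha\beta$ is a basis of $\mathrm M_2(F)$, and each
generator is determined by its traces against this basis. These traces, and
those of $\alpha,\beta,\alpha\beta$, lie in a finite set. So up to conjugacy
there are finitely many possibilities for $\Lambda$ with its generators.

By Theorem \ref{thm:SA}, the elements of $B(\Lambda)^1$ in the adelic closure
of $\Lambda^{(2)}$ form an arithmetic lattice $\overline\Lambda$ acting on
$Z$. It depends only on $\Lambda$, so it also belongs to a finite list. Since
$\Gamma$ contains a principal congruence subgroup, it is closed in $\SL(2,F)$
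for the adelic topology. Hence $\overline\Lambda\subset\Gamma_Z$. Only
finitely many discrete groups contain $\overline\Lambda$. This gives (ii) and
the first part of (i).

Finally, $\Lambda$ has no fixed point on the boundary of any factor $\HH$. So
the points moved at most $R$ by its generators form a compact set, which
depends only on the model.
\end{proof}

\paragraph{Choice.}
For each lattice that occurs in (i), fix disjoint invariant cusp
neighbourhoods $\{Y_\xi>1\}$. Here $Y_\xi$ is proportional to the geometric
mean of the imaginary parts when $\xi=\infty$. Transport this choice
$\Gamma$-equivariantly to the planes $Z$.

\paragraph{Notation.}
Let $K_Z\subset Z$ be the complement of the cusp neighbourhoods. It is compact
modulo $\Gamma_Z$. Put $Y_Z=\max(1,\sup_\xi Y_\xi)$ on $Z$, and
$t_Z=\dist(\cdot,K_Z)$ on $X$.

\medskip
The finiteness in (i) gives a constant $C=C(d,R)$ with the following
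properties. The point $z$ of the proposition satisfies $t_Z(z)\leqslant C$. On
$Z$ we have $t_Z\leqslant C\log Y_Z$. For every $w\in X$, the group $\Gamma_Z$
is generated by elements moving $w$ at most $2t_Z(w)+C$.

\begin{Lemma}
\label{lem:compare}
For a plane $Z$ as in Proposition \ref{prn:short}, with constants depending
only on $d$ and $R$:

\textup{(i)} $H\leqslant C$ on $K_Z$;

\textup{(ii)} if $\xi=\infty$ is a cusp of $Z$ and $w\in Z$ has $Y_\xi(w)=1$,
then $\Gamma_Z$ contains a nonzero translation $b$ with
$|b_\sigma|\leqslant Cy_\sigma(w)$ for all $\sigma$;

\textup{(iii)} $H_\xi\asymp Y_\xi$ on $Z$.
\end{Lemma}

\begin{proof}
Let $w\in K_Z$ and let $\xi$ be any cusp of $\Gamma$. Some generator $\gamma$
of $\Gamma_Z$ that moves $w$ a bounded distance does not fix $\xi$. Then
$H_{\gamma\xi}(w)\asymp H_\xi(w)$, and Lemma \ref{lem:heights} gives (i). The
stabiliser of a cusp of $Z$ is cocompact on $\{Y_\xi=1\}$, which gives (ii).
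By (i) and (ii), $H_\xi\asymp1$ on $\{Y_\xi=1\}$. Since $H_\xi$ and $Y_\xi$
are proportional on $Z$, (iii) follows.
\end{proof}

\subsection{Strategy}

\paragraph{Notation.}
For $\Gamma$ fine, let $\Lambda_R(z)$ be the group generated by the elements
of $\Gamma$ that move $z$ at most $R$. Let $N_R$ be the set of $z$ for which
$\Lambda_R(z)$ is irreducible, and hence not virtually solvable.

\begin{Proposition}
\label{prn:low}
Given $d$ and $k$, there are $R,c>0$ such that, for every fine $\Gamma$ and
every curve of gonality at most $k$,
\[
\int_{N_R}\omega_{\min}\geqslant ca .
\]
Moreover the monodromy group of the curve contains an irreducible subgroup
generated by elements moving some point at most $R$.
\end{Proposition}

\begin{Proposition}
\label{prn:generic}
Given $d$, $R$ and $\varepsilon>0$, for all but finitely many fine
$(F,\Gamma)$ up to conjugation, every generic curve satisfies
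\[
\int_{N_R}\omega_{\min}\leqslant\varepsilon a .
\]
\end{Proposition}

Taking $\varepsilon<c$ proves Theorem \ref{thm:main} for fine lattices. In
general, pass to a fine sublattice of index at most $3^{4d^2}$. A component of
the preimage of the curve is generic, and its gonality is at most $3^{4d^2}k$.
So the sublattice belongs to a finite set, and therefore so does $\Gamma$.

The next two sections prove the two propositions. The last two deduce
Corollary \ref{cor:av} and Theorem \ref{thm:minimal}. Corollary
\ref{cor:surfaces} is immediate from Theorem \ref{thm:main}.

\section{Curves of gonality at most $k$}
\label{sec:low}

We prove Proposition \ref{prn:low}. In this section lengths refer to the
Poincar\'e metric of $U$, and constants depend only on $d$ and $k$.

\subsection{Cutting the curve}

We use the following theorem of Grigor'yan, Netrusov and Yau \cite{GNY}. For
an annulus $\{r\leqslant\dist(\cdot,p)<r'\}$, its double is
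$\{r/2\leqslant\dist(\cdot,p)<2r'\}$.

\begin{ExternalTheorem}
There is $c_0\in(0,1)$ with the following property. For every finite
non-atomic measure $\mu$ on the round sphere and every $n\geqslant1$, there
are $n$ annuli of measure at least $c_0\mu(S^2)/n$ whose doubles are disjoint.
\end{ExternalTheorem}

We construct disjoint open sets $D_i\subset U$, with smooth compact
boundaries, such that $a'=\sum\omega(D_i)$ satisfies
\begin{equation}
\label{eq:pieces}
a'\geqslant\frac{c_0a}2,\qquad
\sum\len\partial D_i\leqslant\frac{a'}{4d},\qquad
\lambda(D_i)+\len\partial D_i\leqslant C_2 .
\end{equation}

Let $a_0$ be a large constant. If $a\leqslant a_0$, take $D_1=U$ and use Lemma
\ref{lem:euler}. Otherwise let $n=\lceil a/a_0\rceil$, let
$\pi:\overline U\to\PP^1$ have degree at most $k$, and apply the theorem to
$\pi_*\omega$.

Each annulus has a smooth cutoff function, equal to $1$ on it and supported in
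its double, whose Dirichlet energy is at most an absolute constant $C_0$. Its
pullback $\varphi_i$ has energy at most $kC_0$. For at least half of the
indices, the support of $\varphi_i$ has $\lambda$-area at most
$2\lambda(U)/n\leqslant2C_1a_0$. Keep only these indices.

By the coarea formula and Cauchy--Schwarz, some $D_i=\{\varphi_i>t_i\}$ has
smooth compact boundary of length at most $2(kC_0C_1a_0)^{1/2}$. On the other
hand $\omega(D_i)\geqslant c_0a/n\geqslant c_0a_0/2$. This gives
\eqref{eq:pieces} when $a_0$ is large enough.

By the collar lemma, for small $\ell$ the set where the injectivity radius of
$U$ is at most $\ell$ has area and boundary length $O(\ell\,\lambda(U))$. Fix
$\ell$ so small that removing this set from the $D_i$ loses $\omega$-area at
most $a'/4$ and adds boundary length at most $a'/4d$. This is possible by
Lemma \ref{lem:euler}. After a small perturbation of the $t_i$, the components
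of what remains are relatively compact with piecewise smooth boundary. We call
them \textbf{pieces}.

\subsection{Pieces with reducible monodromy}

Suppose a piece $E$ has reducible monodromy. In each factor this monodromy
fixes a point of $\HH$ or of its boundary. So it preserves a primitive of
$\omega_\sigma$ of norm at most $1$: either $(\cosh r-1)\,d\vartheta$ in polar
coordinates, or $dx/y$. By Stokes' formula,
$\omega(E)\leqslant d\len\partial E$.

Such pieces therefore have total $\omega$-area at most $a'/2$. The union $G$
of the other pieces satisfies
\begin{equation}
\label{eq:G}
\lambda(G)\geqslant\omega(G)/d\geqslant c_0a/8d .
\end{equation}

\subsection{Pieces with irreducible monodromy}

Let $E\subset D_i$ be such a piece, and $x\in E$. Since $E$ lies in no
embedded disc, every circle of radius less than $\ell/2$ about $x$ meets $E$.
Each of these circles lies in $D_i$ or meets $\partial D_i$. So the disc of
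radius $\ell/2$ about $x$ contains a definite amount either of the area of
$D_i$ or of the length of $\partial D_i$.

By \eqref{eq:pieces}, an $\ell$-separated subset of $E$ thus has boundedly
many points. Hence $E$ is covered by boundedly many embedded discs of radius
$\ell$, with connected union. The loops in this union are generated by loops
of bounded length based at $x$. By Lemma \ref{lem:pair}, there is a constant
$L$ such that at every $x\in G$ two loops of length at most $L$ have
monodromies $\alpha,\beta$ with $\tr[\alpha,\beta]\ne2$.

Let $B_x$ be the disc of radius $\ell$ about $x$, and put
$R=\sqrt d\,(L+2\ell)$. By the Schwarz lemma, $B_x\subset N_R$. The last
assertion of the proposition also follows.

\begin{Lemma}
There is a constant $\eta>0$ such that
$\int_{B_x}\omega_{\min}\geqslant\eta$ for all $x\in G$.
\end{Lemma}

\begin{proof}
Otherwise take a sequence of examples in which the integral tends to $0$.
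Identify the universal cover of $U$ with the unit disc, with $0$ above $x$.
Normalise each factor by an isometry so that $z_\sigma(0)=i$. By Montel's
theorem we may assume that the maps $z_\sigma$ converge. In the limit
$\min_\sigma|z_\sigma'|$ vanishes on an open set, so one of the limit maps is
constant.

For this $\sigma$, the matrices $\sigma(\alpha)$ and $\sigma(\beta)$ move $i$
by a distance that tends to $0$. Hence $\sigma(\tr[\alpha,\beta])\to2$, while
the other conjugates stay bounded. This is impossible, since
$\tr[\alpha,\beta]-2$ is a nonzero algebraic integer.
\end{proof}

Take a maximal $2\ell$-separated subset of $G$. By \eqref{eq:G}, its
cardinality is at least a constant times $a$, and the corresponding discs
$B_x$ are disjoint. Summing over them proves Proposition \ref{prn:low}.

\section{Generic curves}

\subsection{Reduction to isolated planes}

Let $N_R^m$ be the set of $z\in N_R$ for which the plane of $B(\Lambda_R(z))$
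has degree at least $m$. We prove Proposition \ref{prn:generic} with $N_R^m$
in place of $N_R$, for all $R$ and $\varepsilon$, by descending induction on
$m$. The case $m=1$ is the proposition. For $m=d$, the set $N_R^d$ is empty
for all but finitely many $\Gamma$, by Proposition \ref{prn:short}(ii).

Let $m<d$, and consider the planes of degree $m$ that arise from points of
$N_R$. In this section $C$ and the implied constants depend only on $d$ and
$R$. There is a constant $t_0=t_0(d,R)$ such that the sets
$\{t_Z\leqslant t_0\}$ cover $N_R^m\setminus N_R^{m+1}$.

\paragraph{Choice.}
Let $T$ be a large number, to be fixed in terms of $d$, $R$ and $\varepsilon$.
Call one of these planes $Z$ \textbf{isolated} if $\{t_Z\leqslant T\}$ is
disjoint from $\{t_{Z'}\leqslant T\}$ for every other one $Z'$.

\medskip
Suppose $Z$ is not isolated, and let $t_Z(z)\leqslant t_0$. Since $\Gamma_Z$
is cocompact on $K_Z$, there is a plane $Z'\ne Z$ of the family with
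$t_{Z'}(z)$ bounded in terms of $d$, $R$ and $T$. So for some $R'=R'(d,R,T)$
with $R'\geqslant R$, the group $\Lambda_{R'}(z)$ contains $\Gamma_Z$ and
$\Gamma_{Z'}$. Its algebra contains two distinct algebras of dimension $4m$
over $\Q$. Hence $z\in N_{R'}^{m+1}$.

By induction, the integral over $N_{R'}^{m+1}$ is at most $\varepsilon a/3$
for all but finitely many $\Gamma$. It remains to bound the integral over the
sets $\{t_Z\leqslant t_0\}$ for isolated $Z$. We treat the two kinds of planes
separately, and obtain the bound $\varepsilon a/3$ for each. Sums over $Z$
below are $\Gamma$-invariant, so they make sense on $U$.

\subsection{Case when $Z$ is not complex}

There is a $\sigma$ such that, after a holomorphic change of coordinate,
$z_\sigma=-\bar z_{\sigma^*}$ on $Z$. The function
\[
u_Z=\log\frac{|z_\sigma+z_{\sigma^*}|^2}{4y_\sigma y_{\sigma^*}}
=2\log\cosh\tfrac12\dist(z_\sigma,-\bar z_{\sigma^*})
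\]
is $\Gamma_Z$-invariant and has bounded gradient. It satisfies
$dd^cu_Z=\omega_\sigma+\omega_{\sigma^*}\geqslant\omega_{\min}$.

Put $\varphi_Z=\max(0,\min(1,2-2t_Z/T))$. These functions have disjoint
supports, and $\varphi_Z=1$ on $\{t_Z\leqslant t_0\}$ if $T\geqslant2t_0$.
Lemma \ref{lem:stokes} applied to $\sum\varphi_Z\,d^cu_Z$ gives
\[
\int\sum\varphi_Z\,\omega_{\min}\leqslant Ca/T ,
\]
which is enough for large $T$.

\subsection{Case when $Z$ is complex}

Here the potential has a pole along $Z$. It cannot be cut off where $Z$ enters
a cusp, so we use a tube that narrows there.

\paragraph{Notation.}
Choose coordinates in which $z_\sigma=z_{\sigma^*}$ on $Z$. Put
\[
f_\sigma=z_\sigma-z_{\sigma^*},\qquad
\delta^2=\sum_{\sigma\ne\sigma^*}\frac{|f_\sigma|^2}{y_\sigma y_{\sigma^*}} .
\]
Extend $Y=Y_Z$ to $X$ as a function of the coordinates $z_{\sigma^*}$. Both
$\delta$ and $Y$ are $\Gamma_Z$-invariant. We have
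$|\nabla\log Y|\leqslant C$ and $|\nabla\delta|\leqslant C(1+\delta)$.

\paragraph{Choice.}
Let $n$ be a large integer and $T\geqslant Cn$. Let $\rho=2^j$, where
$n<j\leqslant2n$ is chosen below. Put
\[
\varphi_Z=\max(0,\min(1,2-\delta Y/\rho)),\qquad
S_Z=\{\rho<\delta Y<2\rho\}.
\]
For large $n$ we have $\varphi_Z=1$ on $\{t_Z\leqslant t_0\}$.

\medskip
We first control the overlaps of the tubes $\{\delta Y\leqslant2\rho\}$. The
part of a tube where $\delta\geqslant1$ or $Y\leqslant\rho$ lies in
$\{t_Z\leqslant C\log\rho\}$. So these parts are disjoint for different $Z$.

The remaining part is
\[
I_Z=\{\delta Y\leqslant2\rho,\ \delta<1,\ Y>\rho\}.
\]
At a point of $I_Z$ we have $Y=Y_\xi$ for a cusp $\xi$ of $Z$. By Lemma
\ref{lem:compare}, $H=H_\xi\asymp Y$ there, and $H\geqslant\rho/C\geqslant2$.

Move $\xi$ to $\infty$. The \textbf{direction} of $z$ is the class of
$(\log y_\sigma)$ in $\R^d/\R(1,\dots,1)$. The directions of the points of $Z$
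form an affine subspace $A_Z$, and points of $I_Z$ have direction at bounded
distance from $A_Z$.

\begin{Lemma}
\label{lem:overlap}
Consider the isolated complex planes with cusp $\xi$.

\textup{(i)} A ball of bounded radius meets at most $C$ distinct subspaces
$A_Z$.

\textup{(ii)} If $Z\ne Z'$ and $A_Z=A_{Z'}$, then $I_Z$ and $I_{Z'}$ do not
meet in $\{H_\xi>1\}$.
\end{Lemma}

\begin{proof}
(i) Represent the centre of the ball by $y$ with $H_\xi(y)=1$. If $A_Z$ meets
the ball, Lemma \ref{lem:compare} gives a nonzero translation $b\in\Gamma_Z$
with $|b_\sigma|\leqslant Cy_\sigma$. The blocks of $Z$ and the numbers
$|b_\sigma|$ determine $A_Z$. No nonzero translation in $\Gamma$ satisfies
$|b_\sigma|<y_\sigma$ for all $\sigma$. By the pigeonhole principle, there are
therefore at most $C$ possibilities for $b$.

(ii) In coordinates adapted to $Z$, the plane $Z'$ is given by
$f_\sigma=s_\sigma$ with $s_\sigma$ real. At a common point of $I_Z$ and
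$I_{Z'}$ we have $Y_Z\asymp Y_{Z'}$, so
$|s_\sigma|\leqslant C\rho\,y_{\sigma^*}/Y$. Consider the points of $Z$ and
$Z'$ with coordinates $x_{\sigma^*}+iy_{\sigma^*}/Y$. They are at bounded
distance from $K_Z$ and $K_{Z'}$ respectively, and within $C\log\rho$ of each
other. This contradicts isolation.
\end{proof}

So the tubes overlap with multiplicity at most $C$.

For $\epsilon>0$, put $u_Z=\log(\delta^2+\epsilon^2)$. Away from the zeros of
$f_\sigma$, the logarithm of the corresponding term of $\delta^2$ has $dd^c$
equal to $\omega_\sigma+\omega_{\sigma^*}$. The logarithm of a sum of
exponentials is convex, so
\[
dd^cu_Z\geqslant\frac{\delta^2}{\delta^2+\epsilon^2}\,\omega_{\min}.
\]
Moreover $\nabla u_Z$ is bounded, and
$|\nabla u_Z|\leqslant2|\nabla\log\delta|$. On $S_Z$ we have
$|\nabla\varphi_Z|\leqslant C(1+|\nabla\log\delta|)$.

Apply Lemma \ref{lem:stokes} to $\sum\varphi_Z\,d^cu_Z$ and let
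$\epsilon\to0$. \emph{Since the curve is generic}, $\delta$ vanishes only at
isolated points of its lifts. We obtain
\begin{equation}
\label{eq:shell}
\int\sum_Z\varphi_Z\,\omega_{\min}\leqslant
C\int\sum_Z\mathbf 1_{S_Z}\bigl(1+|\nabla\log\delta|^2\bigr)\,\omega .
\end{equation}

On $S_Z\cap\{\delta\geqslant1\}$, the gradient of $\log\delta$ is bounded.
These sets are disjoint as $Z$ and $j$ vary. So we can choose $j$ for which
their total contribution to \eqref{eq:shell} is at most $Ca/n$.

The rest of $S_Z$ lies in $I_Z$. To treat it, fix a smooth function $\kappa$
of the numbers $\log(y_\sigma/y_{\sigma^*})$. We take it equal to $1$ when
they all lie in $[-1,1]$, and to $0$ when one of them is outside $[-2,2]$. In
coordinates adapted to $Z$ with $\xi=\infty$, put
\[
g_{A,\sigma}=\kappa\,H_\xi\cdot(y_\sigma/y_{\sigma^*}-1).
\]
This function depends on $Z$ only through $A=A_Z$.

On $S_Z\cap I_Z$ we have $\kappa=1$ and $\delta H\asymp\rho$. There
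$g_{A,\sigma}=H\operatorname{Im}f_\sigma/y_{\sigma^*}$, so
$|g_{A,\sigma}|\leqslant C\rho$. Differentiating this formula and using the
Cauchy--Riemann equations gives
\[
|\nabla f_\sigma|/y_{\sigma^*}\leqslant C\,(|\nabla g_{A,\sigma}|+\rho)/H .
\]
Hence
\[
|\nabla\log\delta|\leqslant
C\Bigl(1+\rho^{-1}\sum_\sigma|\nabla g_{A,\sigma}|\Bigr).
\]

By Lemma \ref{lem:overlap}, the contribution of the sets $S_Z\cap I_Z$ to
\eqref{eq:shell} is at most
\[
C\,\omega\{H\geqslant\rho/C\}+\frac C{\rho^2}\int_{H\geqslant2}
\sum_{A,\sigma}\mathbf 1_{\{|g_{A,\sigma}|\leqslant C\rho\}}
|\nabla g_{A,\sigma}|^2\,\omega .
\]
The first term is at most $Ca/n$ by \eqref{eq:deep}. The second is at most
$Ca/\rho$ by Lemma \ref{lem:slab} below. So \eqref{eq:shell} is at most
$Ca/n$. Choosing $n$, and then $T$, completes the induction.

The proof of Theorem \ref{thm:main} thus rests on one last estimate.

\begin{Lemma}
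\label{lem:slab}
We have
\[
\int_{H\geqslant2}\sum_{A,\sigma}
\mathbf 1_{\{|g_{A,\sigma}|\leqslant C\rho\}}
|\nabla g_{A,\sigma}|^2\,\omega\leqslant C'\rho\,a ,
\]
where $C'$ depends only on $C$, $d$ and $R$.
\end{Lemma}

\begin{proof}
The $y_\sigma$ are harmonic on the curve. So the Laplacian of a function of
$y$ is its real Hessian evaluated on the gradients $\nabla y_\sigma$. Let
$v_\sigma=\nabla\log y_\sigma$, and let $\bar v$ be the mean of the
$v_\sigma$. On $\{H>1\}$,
\[
-\Delta H=\frac Hd\sum|v_\sigma-\bar v|^2 .
\]
Each $g=g_{A,\sigma}$ is homogeneous of degree one in $y$, so $y$ is in the
kernel of its Hessian. Also $y_\sigma y_\tau\partial_\sigma\partial_\tau g$ is
$O(H)$. Therefore $|\Delta g|=O(-\Delta H)$. Likewise $g$ and $\nabla g$ are
$O(H)$. By Lemma \ref{lem:overlap}(i), only boundedly many of the $g$ are
nonzero near a given point.

Let $\Phi(s)=\sqrt{s^2+\rho^2}-\rho$. Then $|\Phi'|\leqslant1$ and $\Phi''>0$,
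and $\Phi''\asymp1/\rho$ for $|s|\leqslant C\rho$. For a large constant $C_3$,
the function
\[
\Psi=\sum_{A,\sigma}\Phi(g_{A,\sigma})-C_3H
\]
on $U\cap\{H>1\}$ satisfies
\[
\Psi\leqslant0,\qquad|\nabla\Psi|=O(H),\qquad
\Delta\Psi\geqslant\sum\Phi''(g_{A,\sigma})\,|\nabla g_{A,\sigma}|^2 .
\]
The height $H$ tends to infinity at the punctures of $U$. Being subharmonic
and bounded above, $\Psi$ extends subharmonically across them.

Let $\chi$ be a smooth increasing function of $H$, equal to $0$ for
$H\leqslant3/2$ and to $1$ for $H\geqslant2$. On the compact curve
$\overline U$,
\[
\int\chi\,dd^c\Psi=-\int\langle\nabla\chi,\nabla\Psi\rangle\,\omega=O(a).
\]
The lemma follows.
\end{proof}

\section{Abelian varieties with real multiplication}

We prove Corollary \ref{cor:av}. Adjoining the $3$-torsion of $A$ to $K$
multiplies the gonality by a bounded factor, and makes all endomorphisms
rational \cite{Si}. The monodromy group $\Lambda$ then acts on the first
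homology $\cL$ of a fibre, which is a $\Z$-lattice in $F^2$. For a suitable
basis of $F^2$, we have $\Lambda\subset\SL(2,F)$ and the period map takes
values in $X$.

The generic Hodge group is the restriction of scalars of $\SL(2)$ from $F$ to
$\Q$ \cite{Ri}. It is almost simple over $\Q$. The connected algebraic
monodromy group is normal in it \cite{An}, and is nontrivial because $A$ is
not isotrivial. So the two groups are equal. By Theorem \ref{thm:SA}, the
closure $\Gamma$ of $\Lambda$ in $\SL(2,F)$, for the adelic topology, is a
congruence lattice.

The base curve maps to a curve of bounded gonality in $\Gamma\backslash X$.
This curve is generic, since the Hodge group is smaller along special
subvarieties. By Theorem \ref{thm:main}, $(F,\Gamma)$ belongs to a finite set.

Now $\Gamma$ preserves $\cL$. So the order
$\End(A_{\overline K})=\{c\in F:c\cL\subset\cL\}$ contains the order
$F\cap\Z[\Gamma]$, which leaves finitely many possibilities. Finally, the
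Galois image is the adelic closure of $\Gamma$. By strong approximation for
$\SL(2)$, its index in the group of the corollary is the index of $\Gamma$ in
the stabiliser of $\cL$ in $\SL(2,F)$. This is bounded, because $\Gamma$ lies
in only finitely many lattices.

\section{Minimal models of Hilbert modular surfaces}

We prove Theorem \ref{thm:minimal}. Let $d=2$ and
$\Gamma=\SL(\cO\oplus\mathfrak a)$, with $D$ large. We use the standard
description of $Y$ \cite[Ch.~II and IV]{vdG}.

Elliptic points have order $2$ or $3$. A point of order $2$ is resolved by a
$(-2)$-curve. A point of order $3$ is resolved by a $(-3)$-curve if it rotates
both factors by the same angle, and by two $(-2)$-curves otherwise.

A cusp is resolved by rational curves $S_j$. They correspond, modulo units, to
the lattice points $A_j$ on the boundary of the convex hull of the totally
positive translations. We have $A_{j-1}+A_{j+1}=b_jA_j$ with
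$b_j\geqslant2$, and $K_Y\cdot S_j=b_j-2$.

By Corollary \ref{cor:surfaces}, every other rational curve on $Y$ is a
modular curve $F_Z$, for a complex plane $Z$ of degree one. We call these
planes \textbf{rational}.

\subsection{Rational modular curves are disjoint}

Apply the last assertion of Proposition \ref{prn:low} to a lift of $F_Z$ to a
fine cover. Together with Proposition \ref{prn:short}(i), it shows that the
groups $\Gamma_Z$ of rational planes belong to a finite list independent of
$D$. In particular Lemma \ref{lem:compare} applies with absolute constants.

Fix $T$. If $D$ is large, then
\begin{equation}
\label{eq:far}
\dist(K_Z,K_{Z'})>T\quad\text{for distinct rational planes }Z,Z' .
\end{equation}
Otherwise $\Gamma_Z$ and $\Gamma_{Z'}$ would have short generators at a common
point. The algebra of the group they generate would be $\mathrm M_2(F)$, and
Proposition \ref{prn:short}(ii) would bound $D$.

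It follows that distinct rational planes are disjoint. Indeed, by Lemma
\ref{lem:compare} and \eqref{eq:far}, a common point would lie deep in a
common cusp, say $\infty$. The two planes would be graphs of real affine maps,
and such graphs coincide if they meet in $\HH^2$. In particular an elliptic
element fixing a point of $Z$ lies in $\Gamma_Z$. So $F_Z$ meets the curve
resolving that point once, transversally.

Now let $\infty$ be a cusp of $Z$, and let $A$ generate the translations in
$\Gamma_Z$. Choose coordinates in which $A=(1,1)$ and $Z$ is the diagonal. Let
$\nu$ be the least positive value of $s_1-s_2$ over the translations
$(s_1,s_2)$ in $\Gamma$. Taking $T$ large in \eqref{eq:far}, we may assume
that distinct rational planes of the form $z_1-z_2=t$ have values of $t$ more
than $6$ apart. In particular $\nu>6$.

A totally positive translation that is not a multiple of $A$ has
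$s_1+s_2>\nu$. So $A$ is a vertex $A_j$ of the convex hull, and $b_j>\nu$. The
plane $z_1-z_2=t$ gives a branch that meets $S_j$ transversally, away from the
nodes of the cusp cycle, at the point with coordinate $e^{2\pi it/\nu}$.

Hence the rational modular curves are smooth and pairwise disjoint on $Y$.
Moreover, if they meet $S_j$ in $n_j>0$ points in total, then
\begin{equation}
\label{eq:branches}
b_j>6n_j .
\end{equation}

\subsection{The canonical class of $Y^0$}

Let $\Gamma_Z\backslash Z$ have $c$ cusps, and $e_2$ and $e_3$ points of
orders $2$ and $3$. The class $K_Y$ is that of modular forms of weight $2$,
minus the cusp curves, minus one third of the $(-3)$-curves resolving elliptic
points. Therefore
\[
K_Y\cdot F_Z=2\Bigl(-2+c+\frac{e_2}2+\frac{2e_3}3\Bigr)-c-\frac{e_3}3
=c+e_2+e_3-4 .
\]
So $K_Y\cdot F_Z\geqslant0$ unless $\Gamma_Z$ is a triangle group, in which
case $F_Z$ is exceptional.

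The table lists the possible triangle groups. In it, $E$ and $E'$ are the
curves resolving the points of orders $2$ and $3$ on $F_Z$. The last column is
the contribution to $K_Y$ minus the pullback of $K_{Y^0}$.

\medskip
\begin{center}
\begin{tabular}{ccc}
\hline
signature & blown down & contribution\\
\hline
$(2,3,\infty)$ & $F_Z,\ E,\ E'$ & $4F_Z+2E+E'$\\
$(2,\infty,\infty)$ & $F_Z,\ E$ & $2F_Z+E$\\
$(3,3,\infty)$, $(3,\infty,\infty)$, $(\infty,\infty,\infty)$
  & $F_Z$ & $F_Z$\\
\hline
\end{tabular}
\end{center}
\medskip

These configurations are disjoint from each other and from the remaining
rational modular curves. The $(-3)$-curves in the last row become
$(-2)$-curves, and the other curves resolving elliptic points are unchanged.

By \eqref{eq:branches}, the image of a cusp curve $S_j$ has canonical degree
at least $b_j-2-4n_j\geqslant0$. So $K_{Y^0}$ is nonnegative on every rational
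curve of $Y^0$. Hence $Y^0$ contains no exceptional curve, and Theorem
\ref{thm:minimal} is proved.

\end{document}
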